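\documentclass{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb,enumerate,hyperref}

\newtheorem{thmm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}[lem]{Remark}

\newcommand\ZZ{{\mathbb Z}}
\newcommand\PP{{\mathbb P}}
\newcommand\EE{{\mathbb E}}
\newcommand\A{{\mathcal A}}
\newcommand\B{{\mathcal B}}
\newcommand\eps{\epsilon}
\newcommand\vf{\varphi}
\newcommand{\lev}[2]{\langle #1\rangle_{#2}}
\newcommand{\op}[1]{\operatorname{\mathsf{#1}}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}
\title[Generic power laws without conservation]{Generic power-law correlations
in a probabilistic cellular automaton without conservation law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a probabilistic cellular automaton on $\ZZ$ such that each of its
small perturbations with positive rates has a unique invariant measure, with
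non-summable, polynomially decaying correlations in space and in time. Thus an
open set of local Markov dynamics can be critical, without a conservation law,
an internal symmetry or an infinite separation of time scales. A variant has
infinite susceptibility and polynomial large deviations. The construction uses
fault-tolerant self-simulation, due to G\'acs \cite{Ga}, and sparse
self-simulation, due to T\"orm\"a \cite{To}.
\end{abstract}
\subjclass[2020]{60K35, 82C27, 37B15}
\maketitle

\section{Introduction}

This paper shows that self-organized criticality can be stable under all small
local changes of the dynamics. A \emph{local rule} of radius $r$ on a finite
alphabet $\Sigma$ is a stochastic matrix $\vf$ from $\Sigma^{2r+1}$ to $\Sigma$.
It defines a probabilistic cellular automaton (PCA) $(\eta_t)$ on $\Sigma^\ZZ$:
given $\eta_{t-1}$, the symbols $\eta_t(x)$ are independent with laws
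$\vf(\,\cdot\mid\eta_{t-1}(x-r),\dots,\eta_{t-1}(x+r))$. We exhibit a rule
$\vf_0$ such that, for
\begin{equation}\label{eq:pert}
  \vf=(1-\eps)\vf_0+\eps\vf_1
\end{equation}
with small $\eps>0$ and an \emph{arbitrary} strictly positive rule $\vf_1$,
\begin{itemize}
\item there is only one invariant measure, and it attracts all translation
  invariant initial laws,
\item its correlations decay like a power and are not summable.
\end{itemize}
The alphabet will contain a symbol $\emptyset$, and we write
$\chi_t(x)=1\{\eta_t(x)\neq\emptyset\}$. The shift is denoted by $\sigma$. A
function on $\Sigma^\ZZ$ is local if it depends on finitely many coordinates.

\begin{thmm}\label{thm:main}
Let $0<\alpha<1$ and $0<\delta<\min\{\alpha,1-\alpha\}$. There is a rule $\vf_0$
of radius $2$, and for each $r\geq2$ there is $\eps_r>0$, such that the
following holds for the rule \eqref{eq:pert} whenever $0<\eps\leq\eps_r$ and
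$\vf_1$ is strictly positive of radius $r$.
\begin{enumerate}[a)]
\item There is a unique invariant probability measure $\mu$. For some
  $\gamma>0$, every local $f$ and every initial law,
  \[
    \Big|\frac1t\sum_{s<t}\EE f(\eta_s)-\mu(f)\Big|\leq C_f\,t^{-\gamma}.
  \]
  If the initial law is translation invariant, then
  $|\EE f(\eta_t)-\mu(f)|\leq C_f\,t^{-\gamma}$.
\item In the stationary process, for local $f,g$ and $m\geq1$,
  \[
    |\Cov(f(\eta_0),g(\sigma^m\eta_0))|+|\Cov(f(\eta_0),g(\eta_m))|
    \leq C_{f,g}\,m^{-\alpha+\delta}.
  \]
\item There is $c=c(\vf)>0$ such that in the stationary process, for all
  $n\geq1$, both
  \[
    \sum_{m=0}^n\Cov(\chi_0(0),\chi_0(m))^+\qquad\text{and}\qquad
    \sum_{m=0}^n\Cov(\chi_0(0),\chi_m(0))^+
  \]
  are at least $c\,n^{1-\alpha-\delta}$.
\end{enumerate}
\end{thmm}

By b), the sums in c) are at most $Cn^{1-\alpha+\delta}$. The theorem covers all
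rules with $\vf>(1-\eps_r)\vf_0$ entrywise. These form a non-empty open subset
of the space of all rules of radius $r$ on $\Sigma$.

The question of how local dynamics can be critical without tuning goes back to
Bak, Tang and Wiesenfeld \cite{BTW}. Perturbative and field-theoretic arguments
predict generic power laws in the presence of a conservation law
\cite{GLMS,GLS}. For noisy systems with neither a conservation law nor a
continuous symmetry, exponential decay has been the generic expectation, see
Grinstein \cite{Gr}. Non-conservative candidates, such as the Game of Life
\cite{BCC,BB} and the forest-fire and earthquake automata, have long been
disputed, and Bonachela and Mu\~noz \cite{BM} argue on general grounds that
non-conserving self-organization requires fine tuning. Even sandpiles are
critical only when the driving rate is tuned to zero \cite{DMVZ}.

Rigorous examples of self-organized criticality use a vanishing driving rate on
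the complete graph \cite{RT}, a global feedback \cite{CG}, or conserved
particles that are added only after the system has come to rest \cite{HJJM}. For
PCA with positive rates, the usual criteria for uniqueness come with exponential
estimates, see for instance \cite{LMS,MT}. To our knowledge no open set of PCA
with a unique invariant measure and slower than exponential decay of
correlations was known, in any dimension.

In our model the noise launches avalanches. An avalanche simulates the rule
$\vf_0$ on larger and larger scales, and passes from one scale to the next only
if a coin shows heads. Self-simulation in the presence of noise and the
hierarchy of faults in section~\ref{sec:sim} are ideas of G\'acs \cite{Ga}, see
also \cite{DRS}. Voting among copies of a circuit is due to von Neumann
\cite{vN}. G\'acs's automaton has many invariant measures. T\"orm\"a \cite{To}
showed, for deterministic automata, that a sparse self-simulation can leave the
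point mass at the empty configuration as the only invariant measure. From his
work we also take the device of analysing trajectories in which cells may be
erased at will. The difficulty here is that sparseness and fault tolerance work
against each other: two large structures must destroy each other when they
overlap, while each of them must survive the noise and all smaller avalanches.
No result from these papers is needed, and our self-simulation is an explicit
circuit.

If one gives up the last assertion of Theorem~\ref{thm:main}a), a small change
of the rule makes the susceptibility infinite.

\begin{thmm}\label{thm:susc}
For $\alpha,\delta$ as above there are another rule $\vf_0$ of radius $2$ and
numbers $\eps_r>0$ such that, for all perturbations as in
Theorem~\ref{thm:main}, the uniqueness of $\mu$, the first estimate in a), and
b) hold. Moreover, under $\mu$ the sums $M_n=\sum_{x=0}^{n-1}\chi_0(x)$ satisfy
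$\EE M_n\leq n/4$ and
\[
  c\,n^{2-\alpha-\delta}\leq\Var M_n\leq Cn^{2-\alpha+\delta},\qquad
  c\,n^{-\alpha-\delta}\leq\mu\{M_n\geq n/2\}\leq Cn^{-\alpha+\delta}
\]
for all $n\geq1$, with constants $c,C>0$ depending on $\vf$.
\end{thmm}

\begin{rem}
The alphabets are very large, and exponents are determined only up to $\delta$.
We do not claim that the law of $\eta_t$ converges, without averaging, from
every single initial configuration.
\end{rem}

The rule is defined in section~\ref{sec:rule}, and its deterministic properties
are proved in section~\ref{sec:sim}. Section~\ref{sec:upper} contains the proof
of Theorem~\ref{thm:main}a) and b), and section~\ref{sec:lower} that of c).
Theorem~\ref{thm:susc} is proved in section~\ref{sec:susc}.

\section{The local rule}\label{sec:rule}

Let $Q\leq U$ be large integers. A \emph{site} is a point $v=(x,t)\in\ZZ^2$, and
$t(v)$ is its time coordinate. For $k\geq0$ put
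\[
  \lev{x,t}k=(xQ^k,tU^k),\qquad \|(x,t)\|_k=\max\{|x|Q^{-k},|t|U^{-k}\}.
\]
Let $B_k(v,R)=\{u\in\ZZ^2:\|u-v\|_k\leq R\}$ and
$\Lambda_k=Q^k\ZZ\times U^k\ZZ$. We identify the group $A=\ZZ^2/\Lambda_1$ with
$[0,Q)\times[0,U)$.

\subsection*{Programs}
A \emph{token} $(v,a,\tau,b)$ consists of a site $v$, an \emph{address}
$a\in A$, a \emph{track} $\tau\in\{1,2\}$ and a \emph{value} $b\in A$. Two
tokens at the same site are \emph{compatible} if they are equal, or if they have
the same address and different tracks. We use ten operation symbols:
\begin{itemize}
\item no argument: $\op{seed}=(0,0)$;
\item one argument: $\op{id}(b)=\op{coin}(b)=b$, $\op{zero}(b)=(0,0)$,
  $\op{s}_d(b)=b+(d,1)$ for $d\in\{-1,0,1\}$, and $\op{look}$, defined below;
\item two arguments: $\op{guard}(b,b')=b$ and $\op{meet}(b,b)=b$, where
  $\op{meet}(b,b')$ is undefined for $b\neq b'$.
\end{itemize}
A \emph{branch} consists of a track $\tau$, an operation symbol $o$ and, for
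each argument of $o$, a pair $(d_i,\tau_i)\in\{-1,0,1\}\times\{1,2\}$. An
\emph{instruction} is a set of branches. There are finitely many instructions,
independently of $Q$ and $U$, and we number them. A \emph{program} $I$ assigns
an instruction to each address. It determines $\op{look}(a)=(0,m)$, where $m$ is
the number of $I(a)$. In our program $\op{seed}$ will occur only at the address
$(0,0)$, on track $1$.

Let $X$ be a set of tokens and $H,S\subseteq\ZZ^2$. The token $(v,a,\tau,b)$ is
\emph{derivable at level $k$} from $(X,H,S)$ if $I(a)$ has a branch
$(\tau,o,(d_i,\tau_i)_i)$ such that $X$ contains \emph{premises}
\[
  \big(v-\lev{d_i,1}k,\ a-(d_i,1),\ \tau_i,\ b_i\big)
  \quad\text{with}\quad o((b_i)_i)=b ,
\]
where we also require $v\in H$ if $o=\op{coin}$, and $v\in S$ if $o=\op{seed}$.

\subsection*{The circuit}
We next describe a finite acyclic circuit which computes derivable tokens. Its
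nodes carry operation symbols or the binary symbol $\op{join}$. A $\op{join}$
node may take the value of either of its inputs, even if the other has no value.
All other nodes need values at all their inputs. Longer joins and meets stand
for binary trees.

The circuit has seven identical \emph{lanes} and three further nodes
$Z_0=\op{seed}$, $Z=\op{coin}(Z_0)$ and $Y$. Each lane has outputs $O_0,O_1,O_2$
and inputs $O_0^d,O_1^d,O_2^d$ for $d\in\{-1,0,1\}$. The triple
$(O_0^d,\tau,O_\tau^d)$ encodes the address, track and value of a token at the
predecessor site in direction $d$. We put $Y=\op{coin}(O_0^0)$, using the input
of lane $1$.

A \emph{case} is either a pair $c=(m,\beta)$, where
$\beta=(\tau,o,(d_i,\tau_i)_i)$ is a branch of instruction number $m$ with
$o\neq\op{seed}$, or the symbol $*$, to which we assign track $1$. For
$c=(m,\beta)$ each lane contains nodes
\begin{align*}
  a'&=\op{meet}_i\op{s}_{d_i}(O_0^{d_i}),\qquad
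  b'=\begin{cases}\op{guard}(O_{\tau_1}^{d_1},Y)&\text{if }o=\op{coin},\\
      o((O_{\tau_i}^{d_i})_i)&\text{otherwise},\end{cases}\\
  a_c&=\op{guard}\Big(\op{guard}\big(a',
      \op{meet}(\op{look}(a'),\op{s}_0^m(\op{zero}(a')))\big),\,b'\Big),\qquad
  b_c=\op{guard}(b',a_c).
\end{align*}
The inner $\op{meet}$ tests whether $I(a')$ has number $m$. The lane also
contains $a_*=\op{zero}(Z)$, $b_*=\op{zero}(a_*)$ and
\begin{gather*}
  D=\op{join}_c a_c,\qquad R_0=\op{meet}(D,D),\\
  R_\tau=\op{join}_{c\text{ on track }\tau}\op{guard}(b_c,\op{meet}(a_c,D))
  \qquad(\tau=1,2).
\end{gather*}
These nodes form the \emph{computing part} of the lane. Its \emph{voting part}
is
\begin{equation}\label{eq:vote}
  O_\nu=\op{join}_{J}\op{meet}_{i\in J}R_\nu^{(i)}\qquad(\nu=0,1,2),
\end{equation}
where $J$ runs over the sets of five lanes and $R^{(i)}_\nu$ is the node $R_\nu$
of lane $i$.

A \emph{partial evaluation} of a computing part gives values to some of its
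inputs (including $Y,Z$) and to some of its nodes, each node value arising from
assigned values by the node's operation. For $Y$ and $Z$ it matters only whether
they have a value. Call $(a,\tau,b)$ \emph{proposed} if it is derivable at a
site whose predecessors carry the tokens encoded by the assigned inputs, and
which lies in $H$, resp.\ $S$, exactly when $Y$, resp.\ $Z$, has a value. The
formulas give the following two facts.
\begin{enumerate}[(C1)]
\item Each value in the join tree of $D$, leaves included, is the address of a
  proposed token. Each value in the join tree of $R_\tau$, $\tau=1,2$, is the
  value of a proposed token on track $\tau$. If $R_0=a$ and $R_\tau=b$, then
  $(a,\tau,b)$ is proposed.
\item If $(a,\tau,b)$ is proposed through the case $c$, there is a partial
  evaluation with $D=R_0=a$ and $R_\tau=b$ that uses only the inputs occurring
  in that case.
\end{enumerate}
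The circuit mentions the symbol $\op{look}$ but not its table. Hence it does not
depend on $I$, $Q$ or $U$, and we may use it to define $I$.

\subsection*{The layout}
Let $\theta=10^{-8}$. Let $\kappa$ be a multiple of $8/\theta$ that exceeds $80$
times the number of wires, and let $n_*$ be the number of nodes. Choose a
multiple $Q$ of $2/\theta$ that exceeds $\kappa$, $100n_*/\theta$ and the number
of instructions, and satisfies $Q^\delta\geq300/\theta^2$. Put
\begin{equation}\label{eq:par}
  U=\kappa Q,\qquad q=\frac{Q^{-\alpha}}{QU},\qquad
  \lambda=2Q^{-\alpha}\leq Q^{-\alpha+\delta},\qquad
  (w,h)=(\theta Q,U/4).
\end{equation}
Only $(w,h)$ will be changed in section~\ref{sec:susc}.

We draw the circuit in a plane of \emph{cells} $(x,t)\in\ZZ^2$. The drawing is
called colony $(0,0)$, and its translate by $(eQ,fU)$ is colony $(e,f)$. The
input $O^d_\nu$ of a lane in colony $(0,0)$ is the output $O_\nu$ of the same
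lane in colony $(-d,-1)$. A \emph{chain} is a sequence of cells at consecutive
times, each of which has an $\op{id}$ branch reading the preceding one.

Node number $j\in[0,n_*)$ owns the column $x=100j$. Node $0$ is $Z_0$ and sits
at the cell $(0,0)$ on track $1$. Cut $[0,U)$ into slots of length $10Q$. Give
each wire its own slot, so that wires entering a node precede the wires of the
same colony that leave it, and so that
\begin{itemize}
\item the first wire into each node $R_0$ has its slot in $[U/8,U/4)$,
\item the second wire into each $R_0$ and all wires into voting nodes have
  their slots in $[7U/8,U)$,
\item all other wires have their slots in $[0,U/8)$.
\end{itemize}
The \emph{excursion} of a wire is a chain on track $2$. It starts $Q$ steps
after the beginning of the slot, by reading track $1$ in the column of the
source. It then moves with unit speed to column $2Q$, from there to column $-Q$,
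and from there to the column of the target. This takes less than $8Q$ steps.

Each node other than $Z_0$ sits on track $1$ of its column, one step after the
arrival of its last wire, and has the branch given by its operation. A
$\op{join}$ has two $\op{id}$ branches. If a node has two wires, the earlier one
is continued up the target column by a chain on track $1$. Above each node, a
chain on track $1$ continues up to time $U-1$, and for output nodes up to time
$U+U/8-1$. We write $y_*$ and $z_*$ for the cells of $Y$ and $Z$.

Finally we add a \emph{pad} on track $2$. At time $U/4$ a chain reads the column
of the node $D$ of lane $1$, moves left to column $0$, and stays there up to
time $U/2+h-1$. Each cell $(x,t)$ with $0<x<w$ and $U/2-w+x\leq t<U/2+h$ copies
track $2$ from $(x-1,t-1)$. So the pad contains the rectangle
\[
  \Pi=[0,w)\times[U/2,U/2+h).
\]

No track of a cell is used twice in the periodic drawing, so it defines a
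program $I$. An address $a$ is \emph{active} if $I(a)$ is not empty. The rows
$U/2-w\leq t<U/2+h$ are \emph{wide}. A wide row has at most $\theta Q+w$ active
addresses, and any other row at most $\theta Q$.

\subsection*{The rule}
Let $\Sigma$ consist of the sets of pairwise compatible triples $(a,\tau,b)$,
including the empty set. A configuration $X:\ZZ^2\to\Sigma$ is then a set of
tokens, and $v$ is \emph{occupied} if $X(v)\neq\emptyset$. At each site toss a
coin that shows heads with probability $q$, and let $H_0$ be the set of heads.
To update a site, list the tokens there that are derivable at level $0$ from
$(X,H_0,\emptyset)$. Write all of them if they are pairwise compatible, and none
otherwise. The rule $\vf_0$ is this rule in the moving coordinates
\begin{equation}\label{eq:move}
  \eta_t(x)=X(x+t,t).
\end{equation}

We always work with $X$. To realize \eqref{eq:pert}, declare each site
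\emph{irregular} with probability $\eps$, and at irregular sites apply $\vf_1$
by means of a uniform random variable. Coins, irregularities and uniform
variables are all independent and form the \emph{noise}. Let $p>0$ be the least
entry of $\vf_1$. We arrange that an irregular site whose uniform variable is at
most $p$ receives the \emph{seed symbol} $\{((0,0),1,(0,0))\}$, whatever its
neighbours are. The symbol $X(x,t)$ is a function of the noise at $(x,t)$ and of
the symbols $X(x',t-1)$ with $|x'-x|\leq r+1$.

\section{The simulation: deterministic properties}\label{sec:sim}

A \emph{history} consists of $X_0:\ZZ^2\to\Sigma$ and sets
$F_0,H_0,S_0\subseteq\ZZ^2$ such that each token of $X_0$ outside $F_0$ is
derivable at level $0$ from $(X_0,H_0,S_0)$. Derivable tokens are not required
to be present. Define the \emph{faults}, \emph{possible heads} and
\emph{possible seeds} of higher levels by
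\begin{align*}
  F_{k+1}&=\{v: F_k\cap B_{k+1}(v,20)\text{ has $\|\cdot\|_k$-diameter}>50\},\\
  H_{k+1}&=\{v: v+\lev{y_*}k\in H_k,\text{ or }F_k\cap B_{k+1}(v,2)\neq\emptyset\},\\
  S_{k+1}&=\{v: v\in S_k\text{ and }v+\lev{z_*}k\in H_k,
            \text{ or }F_k\cap B_{k+1}(v,2)\neq\emptyset\}.
\end{align*}

Suppose the set of tokens $X_k$ is defined, and let $v$ be any site. In the
\emph{frame of $v$}, the cell $(x,t)$ is the site $v+\lev{x,t}k$. It
\emph{holds} $b$ on track $\tau$ if $X_k$ has a token at this site with address
$(x,t)\bmod\Lambda_1$, track $\tau$ and value $b$. The cells of a lane in a
colony are the columns of its nodes, during the $U$ time steps of the colony,
and the excursions of the wires that end at its nodes. The lane is \emph{clean}
in the colony if none of these cells lies in $F_k$.

We put $(v,a,\tau,b)$ into $X_{k+1}$ if, in the frame of $v$, some lane is clean
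in colony $(0,0)$ and its columns $O_0$ and $O_\tau$ hold $a$ and $b$ on track
$1$ at time $U-1$. From now on, derivability at level $k$ refers to
$(X_k,H_k,S_k)$. Note that tokens of every level may sit anywhere in $\ZZ^2$.

\begin{lem}\label{lem:sound}
For each history and each $k\geq0$:
\begin{enumerate}[a)]
\item Every token of $X_k$ outside $F_k$ is derivable at level $k$.
\item If two tokens of $X_k$ sit at sites $v,v'\notin F_k$ with
  $\|v-v'\|_k\leq\frac12$, then $v=v'$ and the tokens are compatible.
\end{enumerate}
\end{lem}

\begin{proof}
Both claims hold for $k=0$. Assume them for $k$, and work in the frame of a site
$v$. A cell outside $F_k$ holds at most one value per track, and this value
arises by one of the cell's branches from values held in the same frame. So
values can be traced back along clean wires. The colonies $(e,f)$ with
$|e|\leq1$, $f\in\{-1,0\}$ will be called the \emph{six colonies} of $v$. They
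lie in $B_{k+1}(v,3)$. We first note:
\begin{equation}\label{eq:lane}
  \parbox{0.85\textwidth}{If a lane is clean in the six colonies, its computing
  part in colony $(0,0)$ holds a partial evaluation, and each proposed token is
  derivable at $v$ at level $k+1$.}
\end{equation}
Indeed, each input $O^d_\nu$ that is read traces back to the output column at
time $-1$, so the encoded tokens belong to $X_{k+1}$. Suppose a value is read
from the column of $Y$. Then either $F_k$ meets $B_{k+1}(v,2)$, or the value
traces back to the $\op{coin}$ branch at $y_*$. In both cases $v\in H_{k+1}$. In
the same way, tracing through $z_*$ to the cell $(0,0)$, a value read from the
column of $Z$ gives $v\in S_{k+1}$.

Now let $v\notin F_{k+1}$. Columns are at least $100$ cells apart, and
excursions in different slots are at least $Q$ steps apart. So $F_k$ meets at
most two lanes in the six colonies. Call the other lanes good. Suppose the
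column $O_\nu$ of a lane that is clean in colony $(0,0)$ holds $b$ at time
$U-1$. By \eqref{eq:vote} there is a set of five lanes in which every good lane
has $R_\nu=b$. Two such sets share at least three lanes, hence a good one.
Applied to the address and the value of one token, this gives a), by (C1) and
\eqref{eq:lane}. Applied to two addresses, or to two values on the same track,
it shows that tokens at $v$ are compatible.

It remains to show that $v=v'$ in b). We may assume that
$v'-v=(\xi Q^k,\zeta U^k)$ with real numbers $|\xi|\leq Q/2$ and
$0\leq\zeta\leq U/2$. In both frames some clean lane has a value at $R_0$, so
both wires from its node $D$ to $R_0$ hold values all along. For $v$ we use the
second wire: some column $x\in[0,Q)$ holds a value at all times in $[U/8,7U/8)$.
For $v'$ we use the first wire. Its excursion passes through a cell $(x',t')$
with $|x'+\xi-x|\leq\frac12$ and $U/8\leq t'<U/4$. Let $t$ be an integer nearest
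to $t'+\zeta$, so that $U/8\leq t\leq3U/4$. The cell $(x,t)$ of the first frame
and the cell $(x',t')$ of the second carry tokens of $X_k$, lie outside $F_k$,
and have $\|\cdot\|_k$-distance at most $\frac12$. By induction they are the
same site and have the same address. Hence
$(\xi,\zeta)=(x-x',t-t')\in\Lambda_1$, which forces $\xi=\zeta=0$.
\end{proof}

\begin{lem}\label{lem:trace}
Let $(u,a,\tau,b)$ be derivable at level $k$, let
$F_k\cap B_{k+1}(u,10)=\emptyset$, and put $v=u-\lev ak$. Then $S_k$ has a point
in $(v+\Lambda_{k+1})\cap B_{k+1}(u,10)$, or $X_{k+1}$ has a token at
$v+\lev{e,-2}{k+1}$ for some $|e|\leq4$.
\end{lem}

\begin{proof}
In the frame of $v$, the colonies $(e,f)$ with $|e|\leq4$, $-2\leq f\leq0$ lie
in $B_{k+1}(u,10)$, so they contain no fault. Track $\tau$ of the cell $a$
belongs to a colony $(e,0)$ with $|e|\leq2$. Trace the token back. If we meet a
$\op{seed}$ branch, the first alternative holds. Otherwise we reach at time $-1$
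an output column of a colony $(e',-1)$ with $|e'|\leq3$. By \eqref{eq:vote} and
(C1), some lane proposes a token in that colony. If it does so through the case
$*$, we trace $Z$ back to a $\op{seed}$ branch. If not, one of the three
predecessors of that colony carries a token of $X_{k+1}$.
\end{proof}

The points $z\in F_k\cup S_k$ are the \emph{sources} of level $k$, and the boxes
$B_{k+1}(z,11)$ are the \emph{grains} of level $k$. A site $u_0$ is
\emph{$K$-deep} if there are active addresses $a_j$ and integers $|e_j|\leq4$
such that the sequence
\begin{equation}\label{eq:chain}
  u_{j+1}=u_j-\lev{a_j}j+\lev{e_j,-2}{j+1}\qquad(0\leq j<K)
\end{equation}
ends at a site $u_K\notin F_K$ that carries a token of $X_K$. Such a sequence
has $\|u_j-u_0\|_j\leq6$. A \emph{$K$-segment} is a set
$\{v+m\mathbf e:0\leq m<Q^K\}$. It is horizontal if $\mathbf e=(1,0)$ and
diagonal if $\mathbf e=(1,1)$, and we consider only these two directions. By
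\eqref{eq:move} they are the space and time directions of $\eta$.

Below, $C$ denotes constants that may depend on $\vf_0$ and $r$, but not on
$\eps$, $\vf_1$ or the levels.

\begin{lem}\label{lem:deep}
For each history and each $K$:
\begin{enumerate}[a)]
\item An occupied site that lies in no grain of level $\leq K$ is $K$-deep.
\item A $K$-segment contains at most $C(Q/2)^K$ sites that are $K$-deep.
\end{enumerate}
\end{lem}

\begin{proof}
a) Apply Lemmas~\ref{lem:sound}a) and~\ref{lem:trace} repeatedly. At each step
$B_{j+1}(u_j,10)$ is contained in $B_{j+1}(u_0,11)$ and so contains no source of
level $j$.

b) We count, from the top, the sequences \eqref{eq:chain} with $u_0$ on the
segment. The site $u_K$ is within $\|\cdot\|_K$-distance $7$ of the first site
of the segment. By Lemma~\ref{lem:sound}b) there are at most $29^2$ choices for
it. Let $u_{j+1}$ be given. Then $u_0$ is confined to a piece of the segment of
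width at most $12Q^{j+1}$, hence to a time interval of at most this length. Fix
$j_1$ with $\kappa^{j_1}\geq12Q$. For $j\geq j_1$ the length is at most $U^j$.
Since
\begin{equation}\label{eq:digits}
  t(u_0)-t(u_{j+1})=\sum_{i\leq j}\big(2U+t(a_i)\big)U^i ,
\end{equation}
there are at most two choices for the row $t(a_j)$. Each row has at most
$2\theta Q$ active addresses, and there are nine values of $e_j$. This leaves at
most $36\theta Q\leq Q/2$ choices for $u_j$. The levels $j<j_1$ contribute a
constant factor.
\end{proof}

\section{Uniqueness and the upper estimate}\label{sec:upper}

Let $F_0$ be the set of irregular sites, $H_0$ the set of heads, and
$S_0=\emptyset$. By induction, the event $\{v\in F_k\}$ depends only on the
noise in $B_k(v,21)$, and the events $\{v\in H_k\}$ and $\{v\in S_k\}$ only on
the noise in $B_k(v,3)$. A box $B_{k+1}(v,101)$ can be covered by $L=10^5QU$
boxes $B_k(\cdot,1)$. From now on $\eps$ is small, depending only on $\vf_0$ and
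$r$. We use the following fact, which is immediate by induction for small
$\eps$: if $k_0$ is fixed, $0\leq y_{k_0}\leq C\eps$, and
\begin{equation}\label{eq:rec}
  0\leq y_{k+1}\leq L^2y_k^2+C\eps\lambda^k\quad(k\geq k_0),
  \qquad\text{then}\quad y_k\leq C'\eps\lambda^k\quad(k\geq k_0).
\end{equation}

\begin{lem}\label{lem:source}
We have $\PP(F_k\cap B_k(v,1)\neq\emptyset)\leq9\eps q^k$ and
$\PP(v\in S_k)\leq C\eps(2q)^k$. Hence $B_k(v,1)$ contains a source of level $k$
with probability at most $C\eps\lambda^k$.
\end{lem}

\begin{proof}
Call the first two probabilities $f_k$ and $s_k$. Two faults at distance more
than $50$ lie in covering boxes whose events are independent. So $f_0\leq9\eps$
and $f_{k+1}\leq L^2f_k^2$, which gives the first bound if $9L^2\eps\leq q$.
Next, $\PP(v\in H_k)\leq q+L\sum_jf_j\leq2q$. The events $\{v\in S_k\}$ and
$\{v+\lev{z_*}k\in H_k\}$ are independent, because $z_*$ lies in a column
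$x\geq100$. Thus $s_0=0$ and $s_{k+1}\leq2q\,s_k+Lf_k$, which gives the second
bound. Finally, $B_k(v,1)$ has at most $9(QU)^k$ sites, and $2qQU=\lambda$.
\end{proof}

A \emph{path} is a sequence of sites in which each step lowers the time by one
and changes the space coordinate by at most $r+1$. Fix $j_0$ with
$Q^{j_0}\geq r+1$. For $j\geq j_0$ let $E_j(v)$ be the event that some path
inside the union of the grains of level $<j$ starts in $B_j(v,1)$ and leaves
$B_j(v,2)$. Let $\B_j(v)$ be the event that $E_j(v)$ occurs or that a grain of
level $\geq j$ meets $B_j(v,3)$. The next proof follows Gou\'er\'e's argument
for the Boolean model \cite{Go}.

\begin{lem}\label{lem:path}
$\PP(\B_j(v))\leq C\eps\lambda^j$ for $j\geq j_0$.
\end{lem}

\begin{proof}
Stop the path when it first leaves $B_j(v,2)$. It then lies in $B_j(v,3)$, so
$E_j(v)$ depends only on the noise in $B_j(v,15)$. Put $\pi_j=\PP(E_j(v))$. By
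Lemma~\ref{lem:source}, $\pi_{j_0}\leq C\eps$.

Suppose that $E_{j+1}(v)$ occurs and that no grain of level $j$ meets
$B_{j+1}(v,3)$. The path then uses only grains of level $<j$, and its endpoints
have $\|\cdot\|_j$-distance more than $Q$. Consider its starting point and its
first point at distance at least $40$ from there. They lie in covering boxes
$B_j(v_1,1)$ and $B_j(v_2,1)$ with $\|v_1-v_2\|_j\geq38$. The events $E_j(v_1)$
and $E_j(v_2)$ both occur, and they are independent. Hence
$\pi_{j+1}\leq L^2\pi_j^2+C\eps\lambda^j$, and \eqref{eq:rec} applies. The grains
of level $i\geq j$ add at most $\sum_{i\geq j}LC\eps\lambda^i$.
\end{proof}

\subsection*{The stationary process}
Let $X^T$ be the process that is empty at all times $\leq-T$. With the sets
above it is a history. A token of level $K$ at $v$ requires an occupied site at
time $t(v)+U^K-1$, whereas $t(u_K)\leq t(u_0)-2U^K$ in \eqref{eq:chain}. So no
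site is $K$-deep for all $K$, and by Lemma~\ref{lem:deep}a) every occupied site
lies in a grain. In particular,
\begin{equation}\label{eq:density}
  \PP(X^T(u)\neq\emptyset)\leq C\eps\leq\tfrac14 .
\end{equation}

Fix $u$ and $j\geq j_0$. Let $W$ be the configuration that obeys the update rule
at those sites of $B_j(u,2)$ which lie in a grain of level $<j$, and is empty
elsewhere. Its symbol $W_j(u)$ at $u$ depends only on the noise in $B_j(u,15)$.
We claim that, whenever $B_j(u,2)$ lies after time $-T$,
\begin{equation}\label{eq:local}
  X^T(u)=W_j(u)\qquad\text{outside the event }\B_j(u).
\end{equation}
Indeed, a site of $B_j(u,3)$ at which $X^T$ and $W$ differ is occupied in one of
them, so it lies in a grain of level $<j$. If it is in $B_j(u,2)$, both
configurations obey the rule there, so they also differ one step earlier. Thus a
difference at $u$ would produce a path as in $E_j(u)$.

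By \eqref{eq:local} and Lemma~\ref{lem:path}, $X^T$ converges almost surely as
$T\to\infty$. The limit $X^\infty$ obeys the rule, is stationary under $\ZZ^2$,
and at each time is independent of the later noise. Its law at a fixed time is
therefore an invariant measure $\mu$. The estimates \eqref{eq:density} and
\eqref{eq:local} pass to $X^\infty$.

\medskip\noindent
\textbf{Proof of Theorem~\ref{thm:main}b).}
The two observables depend on fixed finite sets of sites, the second translated
by $(m,0)$ or $(m,m)$. Choose $j$ with $40Q^j\leq m<40Q^{j+1}$, and replace each
$X^\infty(u)$ by $W_j(u)$. For large $m$ the observables become independent.
They are changed with probability at most
$C_{f,g}\lambda^j\leq C'_{f,g}m^{-\alpha+\delta}$. \qed

\medskip\noindent
\textbf{Proof of Theorem~\ref{thm:main}a).}
Let $X$ and $X'$ start at time $0$ from any two configurations and use the same
noise. Extend them by $\emptyset$ to negative times. They become histories when
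we add the half plane $\{t\leq0\}$ to $F_0$. Let $\Gamma$ be a $K$-segment at
times $\geq100U^{K+1}$, and let $j_0\leq j\leq K$. Inside the boxes $B_j(u,3)$,
$u\in\Gamma$, the added half plane does not affect the grains of level $\leq K$.

If $X(u)\neq X'(u)$ for some $u\in\Gamma$, there is a path of disagreements in
$B_j(u,3)$ that starts at $u$ and leaves $B_j(u,2)$. Each of its sites is
occupied in $X$ or in $X'$. By Lemma~\ref{lem:deep}a), either $\B_j(u)$ occurs,
or $B_j(u,3)$ contains a site that is $K$-deep for one of the two histories.
Apply Lemma~\ref{lem:deep}b) to the translates of $\Gamma$ by the points of
$B_j(0,3)$. This gives
\[
  Q^{-K}\sum_{u\in\Gamma}\PP(X(u)\neq X'(u))\leq C\lambda^j+C(QU)^j2^{-K}.
\]
Take $j$ maximal with $(QU)^j\leq2^{K/2}$. The right side is then at most
$C\rho^K$ for some $\rho<1$.

Let $X'$ have initial law $\mu$, independently of the initial configuration of
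$X$. Given $t$, take $K$ maximal with $100U^{K+1}\leq\sqrt t$, and cut the time
interval $[\sqrt t,t)$ into pieces of length $Q^K$ and a shorter remainder. The
estimate for diagonal segments gives the first bound in a). That bound implies
the uniqueness of $\mu$. If the initial law of $X$ is translation invariant, the
probability of a disagreement is constant along horizontal segments, and the
second bound follows. \qed

\section{The lower estimate}\label{sec:lower}

So far we have only shown that tokens have a cause. We now show that large
avalanches do occur. Fix $K\geq1$ and $T\geq1$, and put
\[
  c_k=\lev{z_*}k+\sum_{j<k}\lev{y_*}j .
\]
Let $\Omega_K$ be the event that the origin is irregular with uniform variable
at most $p$, and that the coins at $c_0,\dots,c_{K-1}$ show heads. It has
probability $\eps pq^K$. We write $\PP^*=\PP(\,\cdot\mid\Omega_K)$.

In this section we use, on $\Omega_K$, the history with $X_0=X^T$ in which
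$S_0=\{0\}$ and $F_0$ is the set of irregular sites other than $0$. At every
level its sources are among those of section~\ref{sec:upper}. Let
$N_k=F_k\cup(S_k\setminus\{0\})$ be the set of \emph{stray} sources.

A single stray source can launch an excursion in a wrong frame, and this may
erase all seven lanes. We therefore need larger exceptional sets than the $F_k$.
Let $G_0=F_0$. Let $v\in G_{k+1}$ if $B_{k+1}(v,20)$ meets $N_k$, or if
$G_k\cap B_{k+1}(v,20)$ has $\|\cdot\|_k$-diameter more than $50$.

A token $(u,a,\tau,b)$ of level $k$ is \emph{aligned} if
$u-\lev ak\in\Lambda_{k+1}$. This implies $u\in\Lambda_k$. A site is
\emph{$k$-orderly} if all tokens that are present or derivable there at level
$k$ are aligned, and the derivable ones are pairwise compatible.

\begin{lem}\label{lem:order}
If $B_{k+1}(u,10)$ does not meet $N_k$ and consists of $(k+1)$-orderly sites,
then $u$ is $k$-orderly.
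\end{lem}

\begin{proof}
Tokens present at $u$ are derivable. Apply Lemma~\ref{lem:trace} to a derivable
token with address $a$, and let $v=u-\lev ak$. The coset $v+\Lambda_{k+1}$
contains either the origin or the site of an aligned token of level $k+1$. So
$v\in\Lambda_{k+1}$, the token is aligned, and its address is determined by $u$.

Premises have unique values by Lemma~\ref{lem:sound}b). Hence two different
values can be derivable on one track only at a $\op{join}$ node, in the frame of
$v$, whose two inputs hold different values. In a voting part this is
impossible, because any two sets of five lanes intersect. In a computing part,
(C1) and \eqref{eq:lane} would give two incompatible tokens that are derivable
at $v$ at level $k+1$. But $v$ is $(k+1)$-orderly.
\end{proof}

Define \emph{sure} heads and seeds by $H_0^+=H_0$, $S_0^+=\{0\}$ and
\begin{align*}
  H_{k+1}^+&=\{v: v+\lev{y_*}k\in H_k^+,\ G_k\cap B_{k+1}(v,3)=\emptyset\},\\
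  S_{k+1}^+&=\{v\in S_k^+: v+\lev{z_*}k\in H_k^+,\ G_k\cap B_{k+1}(v,3)=\emptyset\}.
\end{align*}
A lane is \emph{intact} in a colony if none of its cells lies in $G_k$. All
tokens of $X_0$ are called \emph{firm}. A token $(v,a,\tau,b)\in X_{k+1}$ is
firm if, for every lane that is intact in colony $(0,0)$ of the frame of $v$,
the columns $O_0$ and $O_\tau$ hold $a$ and $b$ at time $U-1$ by firm tokens. A
token is \emph{due} at level $k$ if it is derivable from the firm tokens of
$X_k$ together with $H_k^+$ and $S_k^+$.

\begin{lem}\label{lem:complete}
Let $v\notin G_k$, let all sites of $B_k(v,20)$ be $k$-orderly, and let a token
be due at $v$ at level $k$. Then it is firm. If in addition $k\geq1$ and
$G_{k-1}\cap B_k(v,3)=\emptyset$, then for each $a\in\Pi$ a token is due at
$v+\lev a{k-1}$ at level $k-1$.
\end{lem}

\begin{proof}
Let $k=0$. If $v\neq0$, then $v$ is regular and its derivable tokens are
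compatible, so all of them are written. If $v=0$, an aligned token has address
$(0,0)$, where the only branch is $\op{seed}$. This token is present on
$\Omega_K$.

Assume the first claim for $k$, and let $(v,a,\tau,b)$ satisfy the hypotheses
for $k+1$. Then $B_{k+1}(v,20)$ does not meet $N_k$. By Lemma~\ref{lem:order}
all sites of $B_{k+1}(v,10)$ are $k$-orderly. So at every cell of the six
colonies that is not in $G_k$, due tokens are firm.

As in Lemma~\ref{lem:sound}, there is a set $J$ of five lanes that are intact in
all six colonies. The premises of our token are firm, so in these lanes the
corresponding inputs are held by firm tokens at time $-1$. If the branch is a
$\op{coin}$, then $v\in H^+_{k+1}$. In that case no cell of the six colonies is
in $G_k$, and $y_*$ is a sure head. All $\op{coin}$ branches of $I$ have
$d_1=0$, so the column of $Y$ holds firm tokens. If the branch is $\op{seed}$,
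then $v\in S^+_{k+1}$, and the same holds for the columns of $Z_0$ and $Z$.

Now follow the partial evaluation from (C2), cell by cell, in each lane of $J$.
Each of its tokens is due, hence firm. So the columns $R_0$ and $R_\tau$ of
these lanes hold $a$ and $b$ by firm tokens. In any lane that is intact in
colony $(0,0)$, follow the term $J$ of \eqref{eq:vote} in the same way. Its
outputs then hold $a$ and $b$ by firm tokens at time $U-1$. All lanes are clean,
so $(v,a,\tau,b)$ belongs to $X_{k+1}$, and it is firm.

Under the additional hypothesis we may include lane $1$ in $J$. The value of its
node $D$ then spreads over the whole pad.
\end{proof}

A site $u$ is \emph{calm} if $B_{j+1}(u,100)$ does not meet $G_j\cup N_j$ for
any $j\geq0$. This does not depend on $T$. For $P\subseteq A$ write
$P^{[K]}=\{\sum_{j<K}\lev{a_j}j:a_j\in P\}$.

\begin{lem}\label{lem:calm}
\begin{enumerate}[a)]
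\item $\PP^*(u\text{ is calm})\geq\frac9{10}$ for all $u$ and $K$.
\item Almost surely on $\Omega_K$, if $0,c_0,\dots,c_{K-1}$ are calm, then every
  calm site of $\Pi^{[K]}$ is occupied.
\end{enumerate}
\end{lem}

\begin{proof}
a) For $z\neq0$, the event $\{z\in S_k\}$ depends on the irregular sites other
than $0$ and on the coins at $z+c_l$, $l<k$. The space coordinates of the $c_l$
are positive and grow by a factor of more than $100$ at each step, so their
nonzero differences are distinct. Hence at most one of the coins at $z+c_l$ is
fixed by $\Omega_K$, and conditioning raises the probability by at most the
factor $1/q$. By Lemma~\ref{lem:source},
$\PP^*(N_k\cap B_k(v,1)\neq\emptyset)\leq C\eps\lambda^k$ for all $v$.

The measure $\PP^*$ is a product measure, and $\{v\in G_k\}$ depends only on the
noise in $B_k(v,21)$. So $g_k=\sup_v\PP^*(G_k\cap B_k(v,1)\neq\emptyset)$
satisfies $g_0\leq9\eps$ and $g_{k+1}\leq L^2g_k^2+C\eps\lambda^k$. By
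\eqref{eq:rec}, $u$ fails to be calm with probability at most
$C\eps\leq\frac1{10}$.

b) We first show that for a calm site $u$ and every $j$, all sites of
$B_j(u,50)$ are $j$-orderly. By Lemma~\ref{lem:source} and the Borel--Cantelli
lemma, for all large $i$ the box $B_{i+1}(u,100)$ contains no source of level
$i$. If $j$ is large, a token of $X_j$ at a site $u_j\in B_j(u,51)$ would give,
by Lemma~\ref{lem:trace}, tokens of all levels $i>j$ at times at most
$t(u_j)-2U^i$. This is impossible, since $X^T$ is empty before time $-T$. So for
large $j$ nothing is present or derivable at level $j$ in $B_j(u,50)$.
Lemma~\ref{lem:order} now gives the claim by downward induction on $j$.

Let $k<K$. The sites $v_j=\lev{z_*}k+\sum_{j\leq i<k}\lev{y_*}i$,
$0\leq j\leq k$, satisfy $v_0=c_k\in H_0^+$ and $\|v_j-c_k\|_j\leq1$. Since
$c_k$ is calm, $v_j\in H_j^+$ for all $j\leq k$. In particular
$\lev{z_*}k\in H_k^+$. Since $0$ is calm, it follows that $0\in S_K^+$. So a
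token is due at $0$ at level $K$.

Let $u=\sum_{j<K}\lev{a_j}j\in\Pi^{[K]}$ be calm, and put
$u_j=\sum_{j\leq i<K}\lev{a_i}i$. Then $\|u_j-u\|_j\leq1$, so $u_j\notin G_j$,
the box $B_j(u_j,20)$ is $j$-orderly, and for $j\geq1$ the box $B_j(u_j,3)$
does not meet $G_{j-1}$. Apply Lemma~\ref{lem:complete} successively at
$u_K=0,u_{K-1},\dots,u_0=u$. This yields a firm token at $u$.
\end{proof}

Let $\A$ be the event that $\Omega_K$ occurs and $0,c_0,\dots,c_{K-1}$ are calm.
Calmness is a decreasing event in the indicators of irregular sites and of
heads. Harris's inequality \cite{Ha} states that decreasing events are
positively correlated under a product measure. We apply it under $\PP^*$, use
Lemma~\ref{lem:calm}, and let $T\to\infty$. This gives
\begin{equation}\label{eq:aval}
  \PP(\A)\geq\eps pq^K\big(\tfrac9{10}\big)^{K+1},\qquad
  \PP(X^\infty(u)\neq\emptyset\mid\A)\geq\tfrac9{10}\quad(u\in\Pi^{[K]}).
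\end{equation}

Let $\A(z)$ be the translate of $\A$ by $z$. If $0<\|z\|_K\leq1$, then $\A$ and
$\A(z)$ are disjoint. Indeed, on their intersection $z\in F_0$, hence
$z\in S_1$. The heads at $z+c_k$ then give $z\in S_K\setminus\{0\}$, so that $0$
is not calm.

Now let $V$ be a set of sites of $\|\cdot\|_K$-diameter at most $1$, and let
$\Gamma$ be a finite set with $\Gamma-V\subseteq\Pi^{[K]}$. Let $M$ be the number
of sites of $\Gamma$ that are occupied in $X^\infty$, and put
$\A_V=\bigcup_{z\in V}\A(z)$. This union is disjoint, so \eqref{eq:aval} and
\eqref{eq:density} yield
\begin{equation}\label{eq:union}
  \PP(\A_V)\geq|V|\,\eps pq^K\big(\tfrac9{10}\big)^{K+1},\qquad
  \EE(M\mid\A_V)\geq\tfrac9{10}|\Gamma|,\qquad \EE M\leq\tfrac14|\Gamma| .
\end{equation}
In particular $\Var M\geq\frac14|\Gamma|^2\,\PP(\A_V)$.

\medskip\noindent
\textbf{Proof of Theorem~\ref{thm:main}c).}
Let $P_0=[0,w/2)\times[0,h/2)$ and $P_1=P_0+(0,U/2)$. Then
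$P_0+P_1\subseteq\Pi$ and $|P_0|=|P_1|=\theta QU/16$. Take $V=-P_0^{[K]}$. Let
$\mathbf e$ be $(1,0)$ or $(1,1)$. The set $P_1^{[K]}$ lies in
$[0,Q^K)\times[0,U^K)$, which meets at most $2U^K$ lines of direction
$\mathbf e$. So its intersection $\Gamma$ with one of these lines has
$|\Gamma|\geq\frac12(\theta Q/16)^K$.

Two points of $\Gamma$ differ by $m\mathbf e$ with $|m|<Q^K$. Let $\psi(m)$ be
the covariance of the occupation indicators of $0$ and $m\mathbf e$. Then
$\Var M\leq2|\Gamma|\sum_{0\leq m<Q^K}\psi(m)^+$, and by \eqref{eq:union} and
\eqref{eq:par},
\[
  \sum_{0\leq m<Q^K}\psi(m)^+\geq\frac{|\Gamma|}8\,\PP(\A_V)
  \geq\frac{\eps p}{20}\Big(\frac{\theta^2Q^{1-\alpha}}{300}\Big)^K
  \geq\frac{\eps p}{20}\,Q^{K(1-\alpha-\delta)} .
\]
For $n\geq Q$ choose $K$ with $Q^K\leq n<Q^{K+1}$. For $n<Q$ use $\psi(0)>0$,
which holds because the rates are positive. By \eqref{eq:move}, the two
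directions give the two sums in c). \qed

\section{Infinite susceptibility}\label{sec:susc}

\noindent\textbf{Proof of Theorem~\ref{thm:susc}.}
We keep the construction, but take $(w,h)=(Q,\theta U)$. The pad now fills whole
rows, though only for a short time: there are $Q+\theta U\leq2\theta U$ wide
rows. The values of $w$ and $h$ were used only in Lemma~\ref{lem:deep}b) and in
the proof of Theorem~\ref{thm:main}c) after \eqref{eq:union}.

We check that Lemma~\ref{lem:deep}b) remains true for diagonal segments. Fix one
of the at most $29^2$ possible sites $u_K$, and let $K'=\lfloor K/2\rfloor$.
Since $\kappa\leq Q$, we have $U^{K'}\leq Q^K$. By \eqref{eq:digits}, the rows
$t(a_j)$ are the base $U$ digits of $t(u_0)$ minus a constant. Along the segment
$t(u_0)$ runs through $Q^K$ consecutive integers. So each string of the $K'$
lowest digits occurs at most $2Q^KU^{-K'}$ times. The number of sites for which
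at least $K'/2$ of these rows are wide is therefore at most
\[
  2Q^K\,2^{K'}(2\theta)^{K'/2}\leq C(Q/2)^K .
\]
For the remaining sequences \eqref{eq:chain}, fix the set of levels $j<K'$ whose
row is not wide, and count from the top as before. A level $j\geq j_1$ allows at
most $18\theta Q$ choices if it is in this set, and at most $18Q$ otherwise. The
total is at most
\[
  C\,2^{K'}(18Q)^K\theta^{K'/2}\leq C'(Q/2)^K .
\]
Uniqueness, the first estimate of Theorem~\ref{thm:main}a), assertion b) and
$\EE M_n\leq n/4$ now follow as in section~\ref{sec:upper}. Summing b) gives the
upper bound on $\Var M_n$. Chebyshev's inequality then gives the upper bound on
$\mu\{M_n\geq n/2\}$.

For the lower bounds, let $K\geq1$ be minimal with $Q^K\geq2n$. The set
$\Pi^{[K]}$ consists of $h^K$ full rows of length $Q^K$. Let $-V$ be the union
of their left halves, and let $\Gamma=[0,n)\times\{0\}$. Then
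$\Gamma-V\subseteq\Pi^{[K]}$ and $M=M_n$. By \eqref{eq:union},
\[
  \PP(\A_V)\geq\frac{\eps p}3\Big(\frac9{10}\,\theta\,Q^{-\alpha}\Big)^K
  \geq c\,n^{-\alpha-\delta}.
\]
This gives the lower bound on $\Var M_n$. Finally,
$\EE(n-M_n\mid\A_V)\leq n/10$, so Markov's inequality yields
$\PP(M_n\geq n/2\mid\A_V)\geq\frac45$. \qed

\end{document}
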